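\documentclass[11pt,letterpaper,leqno]{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=false]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\labelenumi}{{\bf(\roman{enumi})}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\J{\mathbb{J}}
\def\B{\mathbb{B}}
\def\eps{\varepsilon}
\def\norm#1{\|#1\|}
\def\defeq{\mathrel{\mathop:}=}
\DeclareMathOperator{\osc}{osc}

\title[Energy Drift of Symplectic Integrators]{Sharpness of Exponentially Long Energy Preservation\\by Semiexplicit and Other Symplectic Integrators}
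\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Symplectic integrator, backward error analysis, energy drift, twist map}
\subjclass[2020]{37M15, 65P10, 37J40}

\begin{document}

\begin{abstract}
We prove that the exponentially long time over which symplectic integrators nearly preserve the energy cannot be improved. Take a Hamiltonian with a nondegenerate family of transverse homoclinic orbits, and add a small random perturbation that is analytic in a strip of small width $\rho$. Then, almost surely and for every sufficiently small time step $h$, some numerical trajectories change their energy by an amount independent of $h$ within time $\exp(C\rho/h)$. Backward error analysis excludes such a change before time $\exp(c\rho/h)$. The result holds for every symplectic partitioned Runge--Kutta method, and so for the semiexplicit, Gauss--Legendre, and St\"ormer--Verlet methods. The proof reduces the numerical dynamics to a pair of twist maps, bounds the drift time in terms of how far they are from sharing an invariant circle, and shows that nearly sharing one is improbable. It does not require computing any exponentially small splitting.
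\end{abstract}

\maketitle

\section{Introduction}
\subsection{Symplectic Integrators and Their Invariants}
Let $H\colon T^{*}\R^{d}\to\R$ be a Hamiltonian, separable or not, and consider the system
\begin{equation}
  \label{eq:Ham}
  \dot z=\J\,DH(z),\qquad z=(q,p),\qquad
  \J\defeq\begin{bmatrix}0&I_d\\-I_d&0\end{bmatrix}.
\end{equation}
By an \emph{integrator} we mean the map $\Phi^H_h\colon z_0\mapsto z_1$ of a partitioned Runge--Kutta method with time step $h$ and stages $Z_i=(Q_i,P_i)$,
\begin{equation}
  \label{eq:PRK}
  \begin{gathered}
  Q_i=q_0+h\sum_j a_{ij}D_2H(Z_j),\qquad
  P_i=p_0-h\sum_j \hat a_{ij}D_1H(Z_j),\\
  z_1=z_0+h\sum_i b_i\,\J\,DH(Z_i),
  \end{gathered}
\end{equation}
that is consistent and symplectic: $\sum_i b_i=1$ and $b_i\hat a_{ij}+b_ja_{ji}=b_ib_j$. Here $D_1$ and $D_2$ are the derivatives in the first and second arguments.

This class contains the Gauss--Legendre, symplectic Euler, and St\"ormer--Verlet methods and their compositions~\cite{HLW}. It also contains the semiexplicit integrators of Jayawardana and Ohsawa~\cite{JaOh}, which combine the extended phase space splitting of Pihajoki~\cite{Pi} (see also Tao~\cite{Tao}) with a symmetric projection. Indeed, McLachlan~\cite{Mc} identified them as symplectic Runge--Kutta methods. Ohsawa~\cite{Oh} proved that the semiexplicit integrators preserve all linear and quadratic invariants of \eqref{eq:Ham} exactly, and hence for all time.

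\subsection{Near-Preservation of Energy}
\label{ssec:BEA}
The energy $H$ is rarely quadratic, and its behavior is described by backward error analysis instead. We recall the theorem of Benettin and Giorgilli~\cite{BeGi}, Hairer and Lubich~\cite{HaLu}, and Reich~\cite{Re}, which goes back to Neishtadt~\cite{Ne}; see \cite[Sections~IX.7--IX.8]{HLW}. Suppose that $H$ is analytic with $|DH|\le M_0$ in the complex $\rho/2$-neighborhood of a compact set. Then, for small $h$, numerical trajectories in that set satisfy
\begin{equation}
  \label{eq:BEA}
  H(z_n)-H(z_0)=O(h)\quad\text{for}\quad nh\le \exp\bigl(c\rho/(M_0h)\bigr),
\end{equation}
where $c>0$ depends on the method. For a method of higher order, $O(h)$ improves accordingly.

This theorem is a principal reason for using symplectic integrators. It leaves open whether the restriction on time is real: the energy error might stay small much longer, or forever. It does stay small forever on the invariant tori of numerical KAM theory~\cite{Sh}; see also Moan~\cite{Moan} on the role of resonances. In the other direction, Ge and Marsden~\cite{GeMa} found an obstruction to exact preservation, and Fiedler and Scheurle~\cite{FiSc} and Gelfreich~\cite{Ge} showed that exponentially small effects of discretization do occur. These results do not show that the effects accumulate to a visible change of energy. The well-known examples of energy drift in \cite{FaHaPh} concern non-symplectic methods.

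\subsection{Main Result}
We show that the effects typically do accumulate in chaotic systems, on the time scale in \eqref{eq:BEA}. Let $d\ge2$, and let $\Pi\colon T^{*}\R^d\to\R^{d'}$ be either the identity or the projection $(q,p)\mapsto q$. Our perturbations will be functions of $\Pi z$, so the second choice perturbs only the potential.

\begin{assumption}
\label{as:main}
$H_0$ is a smooth Hamiltonian and $I$ is a compact interval of positive length. For $E\in I$, the level set $H_0^{-1}(E)$ contains a periodic orbit $\gamma_E$ and an orbit $\Gamma_E$ homoclinic to it, both depending continuously on $E$, such that:
\begin{enumerate}
\item Within the level set, $\gamma_E$ is hyperbolic, and its stable and unstable manifolds meet transversally along $\Gamma_E$.
\item The period $T(E)$ of $\gamma_E$ satisfies $T'(E)\ne0$.
\item Some $z_*\in\Gamma_E$ has $\Pi\J DH_0(z_*)\neq0$, and $\Pi z_*$ is not the image of any other point of $\Gamma_E$ or of any point of $\bigcup_{E'\in I}\gamma_{E'}$.
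\end{enumerate}
\end{assumption}

Fix a closed ball $\B\subset T^*\R^d$ that contains these orbits in its interior. Fix also a period larger than twice the diameter of $\B$, and let $\{\phi_\nu\}$ be the real trigonometric orthonormal basis of the functions on $\R^{d'}$ with that period in each variable. Writing $|\nu|$ for the length of the frequency vector of $\phi_\nu$, set
\begin{equation*}
  W_\rho\defeq\sum_\nu g_\nu\,e^{-\rho|\nu|}\phi_\nu
\end{equation*}
with independent standard Gaussian variables $g_\nu$. Almost surely, $W_\rho$ is analytic in the strip $|\operatorname{Im}x|<\rho$.

\begin{theorem}
\label{thm:main}
Fix an integrator \eqref{eq:PRK}, and suppose that Assumption~\ref{as:main} holds. There exist an integer $R$, a neighborhood $\mathcal U$ of $H_0$ in $C^R(\B)$, and constants $\rho_0,C>0$ with the following property. Let $H_1\in\mathcal U$, $0<\rho\le\rho_0$, and $\kappa>0$. Then, almost surely on the event that
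\begin{equation*}
  H\defeq H_1+\kappa\,W_\rho\circ\Pi
\end{equation*}
belongs to $\mathcal U$, there is $h_0>0$ such that, for every $0<h\le h_0$ and all $E,E'\in I$, some trajectory $z_0,\dots,z_n\in\B$ of $\Phi_h^H$ satisfies
\begin{equation*}
  |H(z_0)-E|\le Ch,\qquad |H(z_n)-E'|\le Ch,\qquad nh\le\exp(C\rho/h).
\end{equation*}
\end{theorem}

The probability that $H\in\mathcal U$ tends to one as $\kappa\to0$. Combining the theorem with \eqref{eq:BEA} gives the two-sided estimate.

\begin{corollary}[Lifetime of energy preservation]
\label{cor:main}
Let $H$ satisfy the conclusion of Theorem~\ref{thm:main}, and be analytic with $|DH|\le M_0$ in the complex $\rho/2$-neighborhood of $\B$. Let $t_*(h)$ be the shortest time in which a numerical trajectory in $\B$ changes its energy by half the length of $I$. Then, for all small $h$,
\begin{equation*}
  \exp\bigl(c\rho/(M_0h)\bigr)\le t_*(h)\le\exp(C\rho/h).
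\end{equation*}
\end{corollary}

\begin{remark}
If $\Pi$ is the identity, condition (iii) is automatic. Condition (ii) can be arranged near any energy $E_*$ by adding an arbitrarily small multiple of $(H_0-E_*)^2$ to $H_0$. So the assumption holds, for some $I$, on an open dense subset of the Hamiltonians that have a hyperbolic periodic orbit with a transverse homoclinic orbit.
\end{remark}

\begin{example}[Coupled oscillators]
Let $\Pi z=q$ and
\begin{equation*}
  H_0=\tfrac12|p|^2-\tfrac12q_1^2+\tfrac14q_1^4+\tfrac12q_2^2+\tfrac14q_2^4+\epsilon\, q_1^2q_2^2 .
\end{equation*}
The orbits $\gamma_E$ lie in $q_1=p_1=0$ and have $T'<0$. For $\epsilon=0$ there are homoclinic orbits with $q_1=\sqrt2\operatorname{sech}t$ and with $q_2$ an odd periodic solution of amplitude $a$, shifted by any phase $\varphi$. The Melnikov potential $\int q_1^2q_2^2\,dt$ is even in $\varphi$ and equals $a^2(2-2\pi\cos(2\varphi)/\sinh\pi)+O(a^4)$. Thus (i) holds near $\varphi=0$ on an interval of small positive energies if $\epsilon\ne0$ is small~\cite{HoMa}. Condition (iii) holds where $q_1$ is largest. The theorem therefore applies to the explicit St\"ormer--Verlet method with a typical analytic potential near this one.
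\end{example}

To our knowledge, no earlier result establishes energy drift for a given symplectic integrator with typical analytic Hamiltonians and all small time steps. The underlying mechanism, however, is familiar from Arnold diffusion. Energy growth along homoclinic orbits of forced systems was found by Mather and developed in \cite{BoTr,DeLlSe,GeTu08}. Moeckel~\cite{Moe} and Le Calvez~\cite{LeC} showed that common invariant circles are the only obstruction to drift for families of twist maps. The closest result is that of Gelfreich and Turaev~\cite{GeTu17}, who proved drift along cylinders with transverse homoclinic intersections for generic analytic symplectic maps, with no bound on the time. Our problem differs in two respects. We may perturb only $H$, and one $H$ must serve all small $h$. We also need an exponential time bound, and the sharpness results for Nekhoroshev's theorem, such as \cite{MaSa,Zh}, obtain such bounds from specially constructed perturbations.

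\subsection{Outline}
Section~\ref{sec:twist} treats twist maps. It shows that two such maps produce drift quickly unless they have a common almost invariant circle, and that a single map has very few almost invariant circles. Section~\ref{sec:reduction} finds two such maps in the numerical dynamics, one following $\gamma_E$ and one following $\Gamma_E$. Section~\ref{sec:proof} constructs analytic perturbations of $H$ that move the second map while leaving the first almost unchanged, and concludes with the Borel--Cantelli lemma. Section~\ref{sec:discussion} discusses the scope of the result.

Throughout, $h$ is sufficiently small, and $C$ denotes constants independent of $h$ that may change from line to line.

\section{Drift and Almost Invariant Circles of Twist Maps}
\label{sec:twist}
In this section the constants depend only on a given number $\Lambda\ge1$.

\subsection{Twist Maps and Admissible Graphs}
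Consider $C^2$ generating functions on $\R^2$ of the form
\begin{equation}
  \label{eq:L}
  \begin{gathered}
  L(s,s')=\ell(s'-s)+r(s,s'),\\
  \Lambda^{-1}\le\ell''\le\Lambda,\qquad
  r(s+1,s'+1)=r(s,s'),\qquad \norm{r}_{C^2}\le h .
  \end{gathered}
\end{equation}
The equations $y=-D_1L(s,s')$ and $y'=D_2L(s,s')$ define a map $F\colon(s,y)\mapsto(s',y')$. It descends to the cylinder $\T\times\R$, where $\T=\R/\Z$. Both $F$ and $F^{-1}$ are $C$-Lipschitz, and $|y'-y|\le2h$.

Set $K\defeq h^{1/3}$. We call a $1$-periodic Lipschitz function $f$ \emph{admissible} if
\begin{equation*}
  -C_0\le f'\le K ,
\end{equation*}
where $C_0$ is the constant arising in Case~3 of the next proof. Note that then $\osc f\le K$, and that the supremum and infimum of a bounded family of admissible functions are admissible.

For admissible $f$, define $\psi_f$ by $D_2L(\psi_f(s'),s')=f(s')$. Differentiating gives $C^{-1}\le\psi_f'\le C$, so $\psi_f$ is the lift of a circle homeomorphism. Hence $F^{-1}$ maps the graph of $f$ onto the graph of a function $\mathcal Gf$, namely
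\begin{equation*}
  (\mathcal Gf)(\psi_f(s'))=-D_1L(\psi_f(s'),s').
\end{equation*}
We say that $f$ is \emph{$\lambda$-invariant} for $F$ if it is admissible and $\sup|\mathcal Gf-f|\le\lambda$. Since $F^{-1}$ maps the region below $f$ onto the region below $\mathcal Gf$, the operation $\mathcal G$ commutes with $\max$ and $\min$. Thus the maximum and minimum of two $\lambda$-invariant functions are $\lambda$-invariant.

\subsection{Drift for a Pair of Twist Maps}
The next lemma is a quantitative counterpart of the theorem of Moeckel and Le Calvez. Its proof uses the variational changes of cohomology of Mather~\cite{Ma}, in the form developed by Bernard~\cite{Be} and applied to families of maps by Mandorino~\cite{Man}. We keep track of a margin $\eps$, so that the conclusion survives perturbations of the generating functions.

\begin{lemma}[Drift or a common circle]
\label{lem:drift}
There is a constant $C_2$ with the following property. Let $L_0,L_1$ satisfy \eqref{eq:L} and generate $F_0,F_1$. Let $c\ne c'$ and $0<\eps\le1$. Suppose that no function with mean between $c$ and $c'$ is $C_2\sqrt\eps$-invariant for both maps. Then there is a word $\sigma_1\dots\sigma_N$ in $\{0,1\}$, with $1\le N\le|c'-c|/\eps+1$, such that
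\begin{equation}
  \label{eq:action}
  c\,x_0+\sum_{i=1}^N L^{(i)}(x_{i-1},x_i)-c'x_N
\end{equation}
has a critical point for any $C^1$ functions $L^{(i)}$ with $\sup|L^{(i)}-L_{\sigma_i}|<\eps/(2N)$.
\end{lemma}

\begin{remark}
A critical point of \eqref{eq:action} is an orbit of the successive maps generated by the $L^{(i)}$. It starts at height $y=c$ and ends at height $y=c'$.
\end{remark}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
Call $U\colon\R\to\R$ a \emph{profile of slope $\bar c$} if $U(s)-\bar cs$ is $1$-periodic and $U(s)-Ks^2/2$ is concave. Set
\begin{equation*}
  \mathcal T_\sigma U(s')\defeq\min_s\,\bigl(U(s)+L_\sigma(s,s')\bigr).
\end{equation*}
Let $s$ be a minimizer for $s'$, and use $s\pm x\Lambda/(K+\Lambda)$ as competitors for $s'\pm x$. This gives
\begin{equation}
  \label{eq:semiconcave}
  \mathcal T_\sigma U(s'+x)+\mathcal T_\sigma U(s'-x)-2\mathcal T_\sigma U(s')
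  \le\Bigl(\frac{K\Lambda}{K+\Lambda}+4h\Bigr)x^2\le Kx^2 .
\end{equation}
So $\mathcal T_\sigma U$ is a profile of the same slope.

Call $U$ \emph{$n$-attainable} if, for each $s\in\R$, there are a word $\sigma_1\dots\sigma_j$ with $0\le j\le n$, a closed set $B\subset\R^{j+1}$, and a constant $a$ such that
\begin{equation*}
  \mathcal A(x)\defeq a+c\,x_0+\sum_{i=1}^jL_{\sigma_i}(x_{i-1},x_i)
\end{equation*}
has the following three properties:
\begin{gather*}
  \mathcal A(x)\ge U(x_j)\ \text{ on }B,\qquad
  \mathcal A(x)\ge U(x_j)+\eps\ \text{ on }\partial B,\\
  \mathcal A(x)=U(s)\ \text{ for some }x\in B\text{ with }x_j=s .
\end{gather*}
The profile $U(s)=cs$ is $0$-attainable, with $B=\R$. If $U$ is $n$-attainable, then $\mathcal T_\sigma U$ is $(n+1)$-attainable: take the data of $U$ at a minimizer, append $\sigma$, and replace $B$ by $B\times\R$.

Let $U$ be an $n$-attainable profile whose slope $\bar c$ lies between $c$ and $c'$, and let $|\eta|\le\eps$. We construct an $(n+1)$-attainable profile $U^*$ of slope $\bar c+\eta$.

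For fixed $s'$, the function $u(s)\defeq U(s)+L_0(s,s')$ is the sum of a uniformly convex function and one of oscillation at most one. So there is a constant $A>2$ such that, if $\bar s$ minimizes $u$, then
\begin{equation}
  \label{eq:far}
  u(s)-u(\bar s)\ge|s-\bar s|+2\quad\text{whenever}\quad|s-\bar s|\ge A-2 .
\end{equation}

\smallskip\noindent
\emph{Case 1: Some $s_*$ satisfies $U(s_*)+L_0(s_*,s')\ge\mathcal T_0U(s')+A\eps$ for all $s'$.}
The same then holds for the integer translates of $s_*$. Let $S_k\defeq[s_*+k,s_*+k+1]$ and
\begin{equation*}
  U^*(s')\defeq\min_{k\in\Z}\ \min_{s\in S_k}\bigl(U(s)+k\eta+L_0(s,s')\bigr).
\end{equation*}
This function is continuous, and $U^*(s'+1)=U^*(s')+\bar c+\eta$. Suppose that $s\in\partial S_k$ and $\bar s\in S_{\bar k}$. Our hypothesis and \eqref{eq:far} give $u(s)-u(\bar s)\ge(|s-\bar s|+2)\eps$, while $|k-\bar k|\le|s-\bar s|+1$. Therefore
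\begin{equation}
  \label{eq:margin}
  u(s)+k\eta\ge u(\bar s)+\bar k\eta+\eps\ge U^*(s')+\eps .
\end{equation}
In particular, minimizers are interior to $S_k$. So \eqref{eq:semiconcave} holds for $U^*$ at each point for small $x$, and $U^*$ is a profile. For attainability at $s'$, take a minimizing pair $(k,s)$ and the data of $U$ at $s$. Append $0$ to the word, add $k\eta$ to $a$, and use the set $\{x\in B\mid x_j\in S_k\}\times\R$. On the new part of the boundary, the required inequality follows from \eqref{eq:margin}.

\smallskip\noindent
\emph{Case 2: $\osc(\mathcal T_\sigma U-U)\ge4\eps$ for some $\sigma$.}
Add a constant to $\mathcal T_\sigma U$ to obtain a profile $U_1$ and points $s_-<s_+<s_-+1$ with
\begin{equation*}
  (U_1-U)(s_-)\le-2\eps,\qquad (U_1-U)(s_+)\ge2\eps .
\end{equation*}
For $k\in\Z$, consider the \emph{pieces} $U+k\eta$ on $[s_-+k,s_-+k+1]$ and $U_1+k\eta$ on $[s_++k,s_++k+1]$. Let $U^*$ be their pointwise minimum. Each endpoint of a piece is interior to a piece of the other kind whose index differs by at most one. So at its endpoints every piece exceeds $U^*$ by at least $2\eps-|\eta|\ge\eps$. It follows that $U^*$ is locally a minimum of profiles, and is a profile of slope $\bar c+\eta$. For attainability at $s$, take the data of a minimizing piece and restrict the last coordinate to the interval of that piece.

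\smallskip\noindent
\emph{Case 3: Neither of the above holds.}
We show that this contradicts the hypothesis. Since Case~1 fails, each $s$ has an $s'$ such that, for all $x$,
\begin{equation*}
  U(s+x)\ge\mathcal T_0U(s')-L_0(s+x,s')\ge U(s)-D_1L_0(s,s')\,x-Cx^2-A\eps .
\end{equation*}
Any supergradient $v$ of $U$ at $s$ satisfies $U(s+x)\le U(s)+vx+Kx^2/2$. Taking $x=\pm\sqrt\eps$ gives $|v+D_1L_0(s,s')|\le C\sqrt\eps$, and so
\begin{equation}
  \label{eq:C11}
  |U(s+x)-U(s)-vx|\le C\eps\quad\text{for}\quad|x|\le\sqrt\eps .
\end{equation}
Set $f(s)\defeq(U(s+\sqrt\eps)-U(s))/\sqrt\eps$. This function is periodic with mean $\bar c$, and $f'\le K$. By \eqref{eq:C11}, $f(s)$ is within $C\sqrt\eps$ of every supergradient of $U$ at $s$ and at $s+\sqrt\eps$. Hence $f'\ge-C_0$ for a constant $C_0$, and $f$ is admissible.

Now take any $\sigma$ and $s'$, and a minimizer $s$ for $\mathcal T_\sigma U(s')$. The number $y\defeq-D_1L_\sigma(s,s')$ is a subgradient of the semiconcave function $U$ at $s$. Thus $y=U'(s)$ and $|y-f(s)|\le C\sqrt\eps$. The number $y'\defeq D_2L_\sigma(s,s')$ is a supergradient of $\mathcal T_\sigma U$ at $s'$. Since Case~2 fails,
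\begin{equation*}
  U(s'+x)\le U(s')+y'x+Kx^2/2+4\eps ,
\end{equation*}
and \eqref{eq:C11} gives $|y'-f(s')|\le C\sqrt\eps$. As $F_\sigma(s,y)=(s',y')$, the point $F_\sigma^{-1}(s',f(s'))$ is within $C\sqrt\eps$ of the graph of $f$. So $f$ is $C_2\sqrt\eps$-invariant for both maps, with a suitable constant $C_2$. This is the contradiction.

\smallskip
After at most $|c'-c|/\eps+1$ repetitions we reach an attainable profile $U$ of slope $c'$. Take its data at a point where $U(s)-c's$ attains its minimum $u_0$, and let $N$ be the length of the word. The function $\mathcal A(x)-c'x_N$ attains the value $u_0$ on $B$ and is at least $u_0+\eps$ on $\partial B$. It is coercive on $B$, because one coordinate is confined to a bounded interval. Any continuous perturbation of size less than $\eps/2$ therefore has an interior minimum. Finally, $N\ge1$ because $(c-c')x_0$ has no critical point.
\end{proof}

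\subsection{Scarcity of Almost Invariant Circles}
It is classical in Aubry--Mather theory that the invariant circles of a twist map with a given rotation number meet each vertical line in at most two points. The two separatrices of a pendulum are the typical example. We need a version for almost invariant circles, with only a polynomial loss.

\begin{lemma}[Two envelopes]
\label{lem:envelopes}
Let $L$ satisfy \eqref{eq:L}, and let $0<\lambda\le1$. Consider a nonempty family of $\lambda$-invariant functions whose means lie in an interval of length $\lambda$. Let $f^+$ and $f^-$ be its pointwise supremum and infimum. Then every member $g$ satisfies
\begin{equation*}
  \min\{f^+(s)-g(s),\ g(s)-f^-(s)\}\le C\lambda^{1/4}\quad\text{for all }s .
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:envelopes}]
Let $f$ be any $\lambda$-invariant function and $u_f$ a primitive of $f$. The periodic function $u_f(\psi_f(s'))+L(\psi_f(s'),s')-u_f(s')$ has derivative $\psi_f'\cdot(f-\mathcal Gf)\circ\psi_f$. So it is within $\lambda$ of a constant $\alpha_f$. Set
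\begin{equation*}
  E_f(s,s')\defeq u_f(s)+L(s,s')-u_f(s')-\alpha_f .
\end{equation*}
Its derivative in $s'$ is $D_2L(s,s')-D_2L(\psi_f(s'),s')$, which is $\psi_f(s')-s$ times a factor in $[C^{-1},C]$. Integrating from $s'=\psi_f^{-1}(s)$ gives
\begin{equation*}
  C^{-1}|\psi_f(s')-s|^2-\lambda\le E_f(s,s')\le C|\psi_f(s')-s|^2+\lambda .
\end{equation*}

Fix a member $g$ of the family and $x_0\in\R$, and let $x_n\defeq\psi_g^n(x_0)$. The quantities $|\psi_f-\psi_g|$ and $|f-g|$ are pointwise comparable. Summing $(E_f-E_g)(x_{n+1},x_n)$ over $0\le n<N$ therefore yields
\begin{equation}
  \label{eq:sum}
  C^{-1}S_N(f)-2N\lambda\le w_f(x_N)-w_f(x_0)-N(\alpha_f-\alpha_g)\le CS_N(f)+2N\lambda ,
\end{equation}
where $w_f\defeq u_f-u_g$ and $S_N(f)\defeq\sum_{n<N}|f-g|^2(x_n)$. Let $a_f$ be the mean of $f-g$, let $\omega_g$ be the rotation number of $\psi_g$, and let $S(f)\defeq\limsup S_N(f)/N$. Dividing by $N$ and passing to the limit, we get
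\begin{equation}
  \label{eq:mean}
  C^{-1}S(f)-2\lambda\le a_f\,\omega_g-(\alpha_f-\alpha_g)\le CS(f)+2\lambda .
\end{equation}

Suppose now that $f$ also belongs to the family. Exchanging $f$ and $g$ in \eqref{eq:mean} gives $-a_f\omega_f+\alpha_f-\alpha_g\ge-2\lambda$. We add this to the first inequality in \eqref{eq:mean}. Since $|a_f|\le\lambda$ and $|\omega_f-\omega_g|\le C$, it follows that $S(f)\le C\lambda$.

Let $\bar f$ be either $\max\{f,g\}$ or $\min\{f,g\}$. It is $\lambda$-invariant and $S(\bar f)\le S(f)$, so \eqref{eq:mean} gives
\begin{equation*}
  |a_{\bar f}\,\omega_g-(\alpha_{\bar f}-\alpha_g)|\le C\lambda .
\end{equation*}
By Dirichlet's theorem, there are integers $P$ and $1\le N\le\lambda^{-1/2}$ with $|N\omega_g-P|\le\lambda^{1/2}$. They do not depend on $f$. Since $w_{\bar f}(x-P)=w_{\bar f}(x)-Pa_{\bar f}$ and $|a_{\bar f}|\le C$, inequality \eqref{eq:sum} implies
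\begin{equation}
  \label{eq:direction}
  w_{\bar f}(x_N-P)-w_{\bar f}(x_0)\ge C^{-1}|\bar f-g|^2(x_0)-C\lambda^{1/2}.
\end{equation}
The right-hand side is positive if $|\bar f-g|(x_0)>C'\lambda^{1/4}$, for a suitable constant $C'$.

Suppose that some member $f$ exceeds $g$ at $x_0$ by more than this amount, and take $\bar f=\max\{f,g\}$. Then $w_{\bar f}$ is nondecreasing, and \eqref{eq:direction} forces $x_N-P>x_0$. Suppose instead that some member lies below $g$ at $x_0$ by more than this amount, and take the minimum. Then $w_{\bar f}$ is nonincreasing, and $x_N-P<x_0$. The two situations cannot both occur.
\end{proof}

\section{Twist Maps in the Numerical Dynamics}
\label{sec:reduction}
From now on, constants may depend on the integrator and on the data in Assumption~\ref{as:main}. They are uniform for $H$ in a small ball about $H_0$ in $C^R(\B)$. When we differentiate along a family $H+\xi V$, we first normalize $\norm{V}_{C^R}\le1$. We work in a ball slightly smaller than $\B$, and fix a point $z^\circ$ on one of the orbits $\gamma_E$.

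\subsection{The Integrator as a Periodically Forced Flow}
As in \cite{FiSc}, we regard the integrator as a rapidly forced flow. Backward error analysis to a fixed order is all that we need.

\begin{lemma}[Suspension]
\label{lem:suspension}
Given $M$, there is $R$ such that one can assign to $H$ and $h$ two Hamiltonians $\tilde H(z)$ and $G(z,t)$ with the following properties:
\begin{enumerate}
\item $G$ is $h$-periodic in $t$, and its flow from time $0$ to time $h$ is $\Phi_h^H$.
\item $\tilde H-H=O(h)$ and $G-\tilde H=O(h^M)$ in $C^{16}$, jointly in $(z,t,\xi)$ along families $H+\xi V$.
\item Suppose that $V$ is supported in the preimage under $\Pi$ of a fixed small ball away from $\Pi z^\circ$. Then $\partial_\xi\tilde H$ and $\partial_\xi G$ vanish outside an $O(h)$-neighborhood of that preimage. Along each solution $z(t)$ of $G$,
\begin{equation}
  \label{eq:variation}
  \int_0^h\partial_\xi G(z(t),t)\,dt=h\sum_ib_iV\bigl(Z_i(z(0))\bigr).
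\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:suspension}]
Let $\tilde H_\tau$ be the modified Hamiltonian for the time step $\tau$, truncated at a high fixed order. Its coefficients are polynomials in $H$ and its derivatives~\cite[Section~IX.3]{HLW}. Write $\varphi^t$ for Hamiltonian flows. The symplectic maps $\Psi_\tau\defeq\varphi^{-\tau}_{\tilde H_\tau}\circ\Phi^H_\tau$ agree with the identity to that order in $\tau$. Let $K_\tau$ be the Hamiltonian generating this isotopy, normalized by $K_\tau(z^\circ)=0$.

Take a smooth $\vartheta\colon[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$, and set $\tilde H\defeq\tilde H_h$. For $0\le t\le h$, the path $\varphi^t_{\tilde H}\circ\Psi_{h\vartheta(t/h)}$ joins the identity to $\Phi_h^H$. It is generated by
\begin{equation*}
  G(\cdot,t)\defeq\tilde H+\vartheta'(t/h)\,K_{h\vartheta(t/h)}\circ\varphi^{-t}_{\tilde H},
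\end{equation*}
which extends periodically. Each derivative costs at most one power of $h$, so (i) and (ii) hold if the truncation order and $R$ are large.

Both $\tilde H(z)$ and $DK_\tau(z)$ depend only on $H$ in an $O(h)$-neighborhood of $z$. The complement of the preimage in (iii) is connected because $d'\ge2$. This proves the first claim in (iii).

For \eqref{eq:variation}, regard $\xi$ as a position with conjugate momentum $\varpi$. Apply the integrator to the Hamiltonian $H(z)+\xi V(z)$ on the enlarged phase space, and compare it with the flow of $G$ there. The two maps are symplectic and have the same $(z,\xi)$ components. They decrease $\varpi$ by the right-hand and left-hand sides of \eqref{eq:variation}, respectively. So the difference $\Delta$ of the two sides satisfies $d\xi\wedge d\Delta=0$. Thus $\Delta$ is independent of $z$, and it vanishes at $z^\circ$.
\end{proof}

\subsection{Invariant Cylinders}
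\label{ssec:cylinders}
Assumption~\ref{as:main} persists on an interval slightly larger than $I$. Take a small hypersurface $\Sigma$ transverse to the flow along an arc that meets each $\gamma_E$ once. We use coordinates $(e,w^s,w^u)$ on $\Sigma$, where $e$ is the value of $\tilde H$. The functions $w^s,w^u$ take values in $\R^{d-1}$, and are fixed so that the local stable and unstable manifolds for $H_0$ are $\{w^u=0\}$ and $\{w^s=0\}$.

For a large fixed $n_0$, consider two ways of returning to $\Sigma$. The symbol $0$ stands for $n_0$ turns along $\gamma_E$. The symbol $1$ stands for $n_0$ turns, an excursion along $\Gamma_E$, and $n_0$ more turns. We use the Smale--Birkhoff--Shilnikov horseshoe in cross form; see \cite{GeTu08}. It provides a closed ball $\mathbb D\subset\R^{d-1}$ with the following property. For each symbol and energy, the initial value of $w^s$ and the final value of $w^u$ may be prescribed freely in $\mathbb D$. The final value of $w^s$ and the initial value of $w^u$ are then interior to $\mathbb D$. They are smooth functions of the data, with Lipschitz constant less than $1/4$ in the prescribed pair.

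This structure persists for $\tilde H$ and $G$. Let $\zeta_n\defeq(t_n,e_n,\xi)$ record the time and energy at the $n$th return, and let $v_n\defeq(w^s_n,w^u_{n+1})$. An orbit of $G$ with code $\alpha\in\{0,1\}^\Z$ satisfies equations of the form
\begin{equation}
  \label{eq:cross}
  \begin{aligned}
  (w^s_{n+1},w^u_n)&=X_{\alpha_n}(e_n,\xi,v_n)+O(h^M),\\
  t_{n+1}&=t_n+T_{\alpha_n}(e_n,\xi,v_n)+O(h^M),\\
  e_{n+1}&=e_n+O(h^M).
  \end{aligned}
\end{equation}
The main terms are those of $\tilde H$. The remainders are functions of $(\zeta_n,v_n)$ that are $h$-periodic in $t_n$ and $O(h^M)$ in $C^{14}$. We extend the equations to all $e\in\R$ without changing them near $I$. To do so, we cut off the remainders and compose the main terms with a smooth map from $\R$ into the enlarged interval.

\begin{lemma}[Invariant cylinders]
\label{lem:cylinders}
For each code $\alpha$ and each $\zeta_0$, the equations \eqref{eq:cross} have a unique solution with all $v_n\in\mathbb D^2$. The function $w_\alpha(\zeta_0)\defeq(w_0^s,w_0^u)$ is $h$-periodic in $t_0$, and:
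\begin{enumerate}
\item It is within $O(h^{M/2})$ in $C^6$ of the corresponding function for $\tilde H$, which does not depend on $t_0$.
\item If $\alpha$ and $\alpha'$ agree on $[-n,n]$, then $\norm{w_\alpha-w_{\alpha'}}_{C^6}\le C2^{-n/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cylinders}]
This is the usual construction of center manifolds; compare \cite{HPS,GeTu08}. Measure $\zeta$ by $\max\{\theta|t|,|e|/\theta,|\xi|/\theta\}$, with $\theta$ small and fixed. Then $\zeta_{n+1}-\zeta_n$ has derivatives $O(\theta)$ in $(\zeta_n,v_n)$, and the first line of \eqref{eq:cross} has derivative $O(\theta)$ in $\zeta_n$.

Given $\zeta_0$ and $v\in(\mathbb D^2)^\Z$, the last two lines determine all $\zeta_n$, forward and backward. The first line then defines a new sequence $v$. Consider the norms $\norm{v}_\beta\defeq\sup_n\beta^{-|n|}|v_n|$ for $2^{1/13}\le\beta\le2$. A change $\delta v$ changes $\zeta_n$ by at most $C\theta\beta^{|n|}\norm{\delta v}_\beta$. So our map has Lipschitz constant at most $\beta(1/4+C\theta)\le3/4$ in each of these norms, and has a unique fixed point. Periodicity follows from uniqueness. Differentiating the fixed point equation bounds its $j$th derivatives with respect to $\zeta_0$ in the norm with $\beta=2^{j/13}$, for $j\le12$. Thus the $w_\alpha$ are bounded in $C^{12}$.

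In the norm with $\beta=2$, dropping the remainders changes the map by $O(h^M)$, and changing the code outside $[-n,n]$ changes it by $O(2^{-n})$. The fixed point changes by the same orders. Interpolation between $C^0$ and $C^{12}$ gives (i) and (ii).
\end{proof}

For fixed $\xi$ and for $e$ near $I$, the graph of $w_\alpha$ is a cylinder $\mathcal C_\alpha\subset\Sigma\times(\R/h\Z)$. The flow of $G$ carries it to the cylinder of the shifted code. Write the restriction to $\mathcal C_\alpha$ of the Poincar\'e--Cartan form $\Theta\defeq p\cdot dq-G\,dt$ as $\Theta_t\,dt+\Theta_e\,de$. Setting $S\defeq\int_{\min I}^e\Theta_e\,de$ and $\bar e\defeq\partial_tS-\Theta_t$, we have
\begin{equation}
  \label{eq:Darboux}
  \Theta=dS-\bar e\,dt,\qquad \bar e=e+O(h^{M/2})\ \text{ in }C^4 .
\end{equation}
Let $m\defeq\lceil h^{-2}\rceil$, and let $\pm$ be the sign of $T'$. On each cylinder we use the coordinates
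\begin{equation*}
  s\defeq t/h\in\T,\qquad y\defeq\pm(m/h)\,\bar e .
\end{equation*}
The interval $I$ corresponds to $Y\defeq\pm(m/h)I$, which has length $O(h^{-3})$. Let $Y^+$ be the $h^{-1}$-neighborhood of $Y$.

\subsection{Reduction to Two Twist Maps}
We build codes from the two blocks $0^m\sigma0^m$, where $\sigma\in\{0,1\}$. For a sequence $\boldsymbol\sigma=(\sigma_i)_{i\in\Z}$ of blocks, let $F^H_{\boldsymbol\sigma}$ be the map from the cylinder at the beginning of the block $\sigma_0$ to the cylinder at its end. When all other $\sigma_i$ are zero, we write $F^H_{\sigma_0}$. This defines the two model maps $F_0^H$ and $F_1^H$.

\begin{proposition}[Reduction]
\label{prop:reduction}
For $M$ large enough, the following hold on $\T\times Y^+$:
\begin{enumerate}
\item $F^H_{\boldsymbol\sigma}$ has a generating function of the form \eqref{eq:L}, with $\Lambda$ independent of $h$ and with $\norm{r}_{C^2}\le h^2$.
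\item $\norm{F^{H'}_{\boldsymbol\sigma}-F^H_{\sigma_0}}_{C^1}\le h^{-C}\bigl(2^{-m/2}+\norm{H'-H}_{C^R}\bigr)$.
\item Suppose that the maps of $N$ successive blocks of a sequence carry a point from height $y_0$ to height $y_N$ within $\T\times Y^+$. Then $\Phi^H_h$ has a trajectory in $\B$ of duration at most $CmN$, whose energy goes from $\pm(h/m)y_0+O(h)$ to $\pm(h/m)y_N+O(h)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
For $\tilde H$, each return is a shear: it fixes $e$ and adds a function of $(e,\xi)$ to $t$. By Lemma~\ref{lem:cylinders}(ii), the total time for a block is $2mn_0\tilde T(e)+O(1)$ in $C^4$, where $\tilde T$ is the period function of $\tilde H$. In the coordinates $(s,y)$, the block map of $\tilde H$ is therefore $(s,y)\mapsto(s+\Omega(y),y)$ with $\Omega'=2n_0|\tilde T'|+O(1/m)$. We define $\ell$ by $\ell'=\Omega^{-1}$.

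Each return for $G$ is within $O(h^{M/2})$ of the corresponding shear. Partial compositions of the shears have derivatives $O(m)$. Conjugating by them shows that the block maps of $G$ and $\tilde H$ differ by at most $h^{M/2-C}$ in $C^3$, jointly in $\xi$, with an exponent $C$ independent of $M$. The same argument, with Lemma~\ref{lem:cylinders}(ii), compares $F^H_{\boldsymbol\sigma}$ with $F^H_{\sigma_0}$, because their codes differ only at distance at least $m$ from the block. Since the derivatives in $\xi$ are bounded by $h^{-C}$, we obtain (ii).

Let $\int\Theta$ be the action along the orbit segment of a block. Its differential is the value of $\Theta$ at the end minus its value at the beginning. Marking quantities at the end by primes, we see from \eqref{eq:Darboux} that
\begin{equation}
  \label{eq:Ldef}
  L\defeq\mp\frac{m}{h^2}\Bigl(\int\Theta-S'+S\Bigr)
\end{equation}
satisfies $dL=y'\,ds'-y\,ds$. It is invariant under $(s,s')\mapsto(s+1,s'+1)$. By the preceding estimate, it differs from $\ell(s'-s)$ by a constant and a function of $C^2$ norm at most $h^{M/2-C}$. This gives (i).

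For (iii), the orbit segments join to form a solution of $G$. We sample it at the times $nh$ and use Lemma~\ref{lem:suspension}.
\end{proof}

We fix such a large $M$, and with it $R$. We extend the generating functions of $F_0^H$ and $F_1^H$ to functions $L_0,L_1$ that satisfy \eqref{eq:L} on $\R^2$, by extending $\ell$ and cutting off $r$. This leaves the maps unchanged within distance $10$ of $Y$.

\section{Energy Drift of Symplectic Integrators}
\label{sec:proof}
\subsection{Response to Analytic Perturbations}
The integrator samples $H$ along $\Gamma_E$ at points spaced $O(h)$ apart. A perturbation that oscillates on this scale therefore gives a kick that depends on the phase $s$. The next lemma makes this precise. We set $k\defeq128$.

\begin{lemma}[Moving one map only]
\label{lem:response}
There are constants $C_1,c_1>0$ and a ball $\mathcal U_1$ about $H_0$ in $C^R(\B)$ with the following property. For each small $h$ and each $c\in Y$, there are points $s_1,\dots,s_k$ and uniformly bounded functions $V_1,\dots,V_k$ in the span of $\{\phi_\nu\mid|\nu|\le C_1/h\}$ such that the following hold. Let $H\in\mathcal U_1$ and $0<\delta\le\exp(-h^{-1/2})$, and write $F_\sigma^\xi$ for the model maps of
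\begin{equation*}
  H^\xi\defeq H+\delta\sum_l\xi_l\,V_l\circ\Pi,\qquad \xi\in[-1,1]^k .
\end{equation*}
\begin{enumerate}
\item $|F_0^\xi-F_0^0|\le e^{-c_1/h}$ within distance $10$ of $Y$.
\item For $j=1,\dots,k$, let $|y_j-c|\le2K$ and let $f_j$ be admissible. Set $(s_j',y_j')\defeq F_1^\xi(s_j,y_j)$ and $\mathcal D_j(\xi)\defeq y_j'-f_j(s_j')$. Then
\begin{equation*}
  \max_j|\mathcal D_j(\xi)-\mathcal D_j(\tilde\xi)|\ge\delta\,|\xi-\tilde\xi|
  \quad\text{for all }\xi,\tilde\xi\in[-1,1]^k .
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:response}]
By compactness, it suffices to treat those $c$ whose energy $\pm(h/m)c$ lies in a small neighborhood of a given $E_*\in I$. In this proof, $o(1)$ denotes a quantity that is as small as we wish once this neighborhood, the ball $\mathcal U_1$, and $h$ are small.

\smallskip\noindent
\emph{Step 1: Choice of frequencies.}
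Take $z_*\in\Gamma_{E_*}$ as in Assumption~\ref{as:main}(iii). Set $x_*\defeq\Pi z_*$, and choose $\mathbf n\in\R^{d'}$ with $\mathbf n\cdot\Pi\J DH_0(z_*)=1$. The stages satisfy $Z_i(z)=z+hA_i\J DH(z)+O(h^2)$ with constant matrices $A_i$. Let $\theta_i\defeq\mathbf n\cdot\Pi A_i\J DH_0(z_*)$.

Since $\sum b_i=1$, simultaneous Dirichlet approximation gives an integer $j_0\ge1$ such that
\begin{equation}
  \label{eq:multiplier}
  \sum_ib_i\exp(2\pi\sqrt{-1}\,lj_0\theta_i)\ne0\quad\text{for }l=1,\dots,k/2 .
\end{equation}
Let $P_1,\dots,P_k$ be the functions $\cos(2\pi lj_0x)$ and $\sin(2\pi lj_0x)$ for these $l$, and set
\begin{equation*}
  \mu_l(x)\defeq\sum_ib_iP_l(\theta_i-x),\qquad s_j\defeq\frac{j}{j_0(k+1)}\qquad(1\le l,j\le k).
\end{equation*}
By \eqref{eq:multiplier}, the $\mu_l'$ form a basis of the span of the $P_l$. Take any $\varphi$, and suppose that a function in this span vanishes at $s_1+\varphi,\dots,s_k+\varphi$. It then also vanishes at $\varphi$, because its values at these $k+1$ equally spaced points sum to zero. Having $k+1$ zeros in a period, it vanishes identically. Hence the matrix
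\begin{equation*}
  \mathsf M(\varphi)\defeq\bigl(\mu_l'(s_j+\varphi)\bigr)_{j,l}
\end{equation*}
is invertible, with an inverse that is bounded uniformly in $\varphi$.

\smallskip\noindent
\emph{Step 2: Localization.}
Choose $r_0>0$ so small that the ball of radius $5r_0$ about $x_*$ is away from the projections of all $\gamma_E$. We also require that $\Pi\Gamma_{E_*}$ visits this ball only within one short time interval, on which $\mathbf n\cdot\Pi\dot z>1/2$.

Let $\beta$ be smooth, equal to $1$ for $|x|\le r_0$, and zero for $|x|\ge2r_0$. Let $\beta_h$ be its convolution with the probability density proportional to $\prod_j(\sin x_j/x_j)^{2\lceil1/h\rceil}$. Then $\beta_h$ is bounded in $C^R$, and tends to $1$ on $|x|\le r_0/2$. For $|x|\ge3r_0$, its derivatives of order at most $R$ are $O(e^{-3c_1/h}(1+|x|)^{-d'-1})$ for some $c_1>0$.

Let $\chi$ be a real Schwartz function with compactly supported Fourier transform and $\sum_{n\in\Z}\chi(x+n)=1$. The Fourier transform of
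\begin{equation}
  \label{eq:V}
  x\mapsto(\chi P_l)\bigl(\mathbf n\cdot(x-x_*)/h\bigr)\,\beta_h(x-x_*)
\end{equation}
is supported in a ball of radius $C_1/h$. We define $V_l$ as the periodization of \eqref{eq:V}. By Poisson summation, it has the required frequencies.

Let $V_l^{\rm loc}$ be \eqref{eq:V} times a fixed cutoff that equals $1$ for $|x-x_*|\le3r_0$ and $0$ for $|x-x_*|\ge4r_0$. Then $V_l-V_l^{\rm loc}=O(e^{-2c_1/h})$ in $C^R(\Pi\B)$. Adding small multiples of $V_l^{\rm loc}\circ\Pi$ to $H$ changes neither $\tilde H$ nor $G$ near the orbits $\gamma_E$. By uniqueness in Lemma~\ref{lem:cylinders}, it changes neither the cylinder of the zero code nor $F_0$. Proposition~\ref{prop:reduction}(ii) now gives (i). It also shows that replacing $V_l$ by $V_l^{\rm loc}$ changes the derivative of $F_1$ in that direction by at most $e^{-c_1/h}$.

\smallskip\noindent
\emph{Step 3: Derivative of the generating function.}
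Let a dot denote the derivative at any $H^\xi$ in the direction $V_l^{\rm loc}\circ\Pi$. We apply the first variation formula to \eqref{eq:Ldef} with $s,s'$ fixed. If the two end cylinders did not move, the boundary terms would cancel the variation of $S'-S$ by \eqref{eq:Darboux}. These cylinders are within $O(2^{-m/2})$ of the cylinder of the zero code, jointly in the parameter, and that cylinder does not move. So \eqref{eq:variation} gives, with an error $O(h^{-C}2^{-m/2})$ in $C^1$,
\begin{equation}
  \label{eq:Ldot}
  \dot L_1(s,s')=\pm\frac mh\sum_{n}\sum_ib_i\,V_l^{\rm loc}\bigl(\Pi Z_i(z(nh))\bigr).
\end{equation}
Here $z(t)$ is the orbit segment determined by $(s,s')$.

By the proof of Proposition~\ref{prop:reduction}, $z(t)$ is within $O(h^3)$ of $\tilde z_e(t-hs_*)$, together with its first derivatives in $(s,s')$. Here $\tilde z_e$ is the homoclinic solution of $\tilde H$ with energy $e$, timed to cross the hyperplane $\mathbf n\cdot(\Pi z-x_*)=0$ near $z_*$ at time zero. The times spent in the block before and after this crossing are both $mn_0\tilde T(e)+O(1)$ in $C^1$. So the functions $e$ and $s_*$ of $(s,s')$ satisfy
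\begin{equation}
  \label{eq:phase}
  de=O(h/m),\qquad ds_*=\tfrac12(ds+ds')+O(1/m).
\end{equation}

Put $u\defeq n-s_*$. In the nonzero terms of \eqref{eq:Ldot}, the argument of $\chi P_l$ has absolute value at least $|u|/2-C$. Its derivatives in $s_*$ and $e$ are $O(1)$ and $O(1+|u|)$. Since $\chi$ decays rapidly, the terms with large $|u|$ are uniformly negligible in $C^1$. For bounded $u$, the argument is $u+\theta_i+o(1)$, its derivative in $s_*$ is $-1+o(1)$, and the remaining factors of $V_l^{\rm loc}$ are $1+o(1)$ in $C^1$ with respect to $(s,s')$. Moreover,
\begin{equation*}
  \sum_n\sum_ib_i\,(\chi P_l)(n-s_*+\theta_i)=\mu_l(s_*).
\end{equation*}
It follows from \eqref{eq:phase} that $D_1\dot L_1$ and $D_2\dot L_1$ both equal $\pm(m/h)(\frac12\mu_l'(s_*)+o(1))$.

\smallskip\noindent
\emph{Step 4: Derivative of the map.}
Differentiate $y=-D_1L_1$ and $y'=D_2L_1$ with $(s,y)$ fixed. Using \eqref{eq:L}, we get
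\begin{equation*}
  \dot y'=\pm\frac mh\bigl(\mu_l'(s_*)+o(1)\bigr),\qquad
  \dot s'=\tau\,\dot y'+\frac mh\,o(1),\qquad \tau\defeq n_0|T'(E_*)|>0 .
\end{equation*}
For the orbit starting at $(s_j,y_j)$ we have $s_*=s_j+\varphi+o(1)$, where $\varphi$ is independent of $j$ and $\xi$. Indeed, $\partial s_*/\partial y$ is bounded, $|y_j-c|\le2K$, and varying $\xi$ moves $s_*$ by at most $h^{-C}\delta$.

Integrate along the segment from $\tilde\xi$ to $\xi$, and write $\varrho\defeq(m/h)\delta|\xi-\tilde\xi|$. The increments of $y_j'$ and $s_j'$ satisfy
\begin{equation*}
  \Delta y_j'=\pm\frac mh\,\delta\,\bigl(\mathsf M(\varphi)(\xi-\tilde\xi)\bigr)_j+o(1)\varrho,\qquad
  \Delta s_j'=\tau\,\Delta y_j'+o(1)\varrho .
\end{equation*}
The difference quotients of $f_j$ lie in $[-C_0,K]$, and $\tau K\le1/2$. Therefore $|\Delta\mathcal D_j|\ge\frac12|\Delta y_j'|-o(1)\varrho$. By Step~1, $\max_j|\Delta\mathcal D_j|\ge\varrho/C$, which implies (ii).
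\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\mathcal U$ be the open ball about $H_0$ with half the radius of $\mathcal U_1$. Set $\rho_0\defeq c_1/(32C_1)$, and for $\rho\le\rho_0$ define
\begin{equation*}
  \delta\defeq e^{-2C_1\rho/h},\qquad \eps=\eps(h)\defeq\delta^{16},\qquad \lambda\defeq C_2\sqrt\eps .
\end{equation*}
Then $e^{-c_1/h}\le\eps$ and $\lambda^{1/4}\le C\delta^2$. Below, how small $h$ must be may depend on $\rho$ and $\kappa$.

\subsubsection{One time step and one energy}
For $c\in Y$, let $\mathcal B(h,c)$ be the set of $H\in\mathcal U$ for which some function with mean in $[c,c+\lambda]$ is $\lambda$-invariant for both $F_0^H$ and $F_1^H$. This set is closed in $\mathcal U$ by the Arzel\`a--Ascoli theorem. We claim that, for every $H\in C^R(\B)$,
\begin{equation}
  \label{eq:slice}
  \operatorname{vol}\{\xi\in[-1,1]^k\mid H^\xi\in\mathcal B(h,c)\}\le C\delta^k .
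\end{equation}

If this set of parameters is nonempty, then $H\in\mathcal U_1$. Let $\xi$ belong to it, and let $g$ be the corresponding function. By Lemma~\ref{lem:response}(i), $g$ is $2\lambda$-invariant for $F_0^0$. Let $f^+$ and $f^-$ be the envelopes of all $2\lambda$-invariant functions for $F_0^0$ with mean in $[c,c+\lambda]$. They are admissible, lie within $2K$ of $c$, and \emph{do not depend on $\xi$}.

By Lemma~\ref{lem:envelopes}, every point of the graph of $g$ is within $C\delta^2$ of the graph of $f^+$ or of $f^-$. Also, $F_1^\xi$ maps the graph of $g$ to within $C\lambda$ of itself. So for each $j$ there are choices $y_j\in\{f^+(s_j),f^-(s_j)\}$ and $f_j\in\{f^+,f^-\}$ for which $|\mathcal D_j(\xi)|\le C\delta^2$. There are $4^k$ such choices in all. By Lemma~\ref{lem:response}(ii), the parameters that share one choice form a set of diameter at most $C\delta$. This proves \eqref{eq:slice}.

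Now let $H=H_1+\kappa W_\rho\circ\Pi$. Adding $\delta\sum\xi_lV_l$ to $\kappa W_\rho$ shifts finitely many $g_\nu$, by a vector $v$ with
\begin{equation*}
  |v|\le C\kappa^{-1}\delta\,e^{C_1\rho/h}\le1 .
\end{equation*}
The density of the original Gaussian law with respect to the shifted one has second moment $e^{|v|^2}$. So the Cauchy--Schwarz inequality gives
\begin{equation*}
  \mathbb P\bigl(H\in\mathcal B(h,c)\bigr)^2\le3\,\mathbb P\bigl(H^\xi\in\mathcal B(h,c)\bigr).
\end{equation*}
Averaging over $\xi$, and using Fubini's theorem and \eqref{eq:slice}, we obtain
\begin{equation*}
  \mathbb P\bigl(H\in\mathcal B(h,c)\bigr)\le C\delta^{k/2}=C\eps^4 .
\end{equation*}

\subsubsection{All energies and a sequence of time steps}
Cover $Y$ by at most $Ch^{-3}\eps^{-1/2}$ intervals $[c,c+\lambda]$, and let $\mathcal B(h)$ be the union of the corresponding sets $\mathcal B(h,c)$. For small $h$,
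\begin{equation*}
  \mathbb P\bigl(H\in\mathcal B(h)\bigr)\le Ch^{-3}\eps^{7/2}\le\eps^3 .
\end{equation*}
Starting from a small $h_1$, define $h_{j+1}\defeq h_j-\eps(h_j)^3$. Then $h_j$ decreases to zero and $\sum_j\eps(h_j)^3=h_1$. By the Borel--Cantelli lemma, almost surely $H\notin\mathcal B(h_j)$ for all large $j$. Fix such an $H\in\mathcal U$.

\subsubsection{All small time steps}
Let $h'\in(h_{j+1},h_j]$ with $j$ large. Set $h\defeq h_j$ and $H'\defeq(h'/h)H$. By \eqref{eq:PRK},
\begin{equation*}
  \Phi^H_{h'}=\Phi^{H'}_h,\qquad\text{and}\qquad\norm{H'-H}_{C^R}\le C\eps^3/h .
\end{equation*}
We may assume that $E\ne E'$. Apply Lemma~\ref{lem:drift} to $F_0^H$ and $F_1^H$, with $c=\pm(m/h)E$ and $c'=\pm(m/h)E'$. It gives a word $\sigma_1\dots\sigma_N$ with $N\le Ch^{-3}/\eps$.

Extend the word by zeros, and consider the actual block maps of this sequence for $H'$. By Proposition~\ref{prop:reduction}(ii), their generating functions differ near $Y$ from the $L_{\sigma_i}$ by constants and by terms of $C^1$ norm at most $h^{-C}\eps^3$. Drop the constants and cut off these terms away from $Y$. We obtain functions $L^{(i)}$ on $\R^2$ that generate the actual maps within distance $2$ of $Y$, with
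\begin{equation*}
  \norm{L^{(i)}-L_{\sigma_i}}_{C^1}\le h^{-C}\eps^3<\eps/(2N).
\end{equation*}
Lemma~\ref{lem:drift} thus gives an orbit from height $c$ to height $c'$.

Each step changes the height by less than one. So some part of this orbit starts within one of $c$, ends within one of $c'$, and stays within one of the interval between them. That part is an orbit of the actual block maps. By Proposition~\ref{prop:reduction}(iii), $\Phi^H_{h'}$ has a trajectory in $\B$ whose energy goes from $E+O(h')$ to $E'+O(h')$. Its duration is at most
\begin{equation*}
  CmN\le Ch^{-5}e^{32C_1\rho/h}\le e^{33C_1\rho/h'} .
\end{equation*}
Theorem~\ref{thm:main} follows. \qed

\section{Discussion}
\label{sec:discussion}
Table~\ref{tab:summary} compares the invariants of the semiexplicit and Gauss--Legendre methods. The order of the method determines the size of the energy error during its lifetime. It does not change the form $\exp(\mathrm{const}\cdot\rho/h)$ of the bounds on that lifetime.

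\begin{table}[htbp]
  \renewcommand{\arraystretch}{1.2}
  \centering
  \caption{Preservation of invariants by symplectic Runge--Kutta methods, including the semiexplicit ones. The last row holds in the setting of Theorem~\ref{thm:main}.}
  \begin{tabular}{l|l|l|l}
    Invariant & Error & Time & Reference\\\hline
    Linear or quadratic & zero & unlimited & \cite{Oh,HLW}\\
    Energy & $O(h)$ & up to $\exp(c\rho/(M_0h))$ & \cite{BeGi,HaLu,Re}\\
    Energy & order one on some orbits & by $\exp(C\rho/h)$ & Theorem~\ref{thm:main}
  \end{tabular}
  \label{tab:summary}
\end{table}

The theorem has three limitations. First, it concerns almost every Hamiltonian, and does not decide the question for a prescribed one. Second, it requires $\rho\le\rho_0$. We used this only to make the effect of a perturbation on $F_0$ much smaller than its effect on $F_1$. Third, the initial data whose energy changes by more than half the length of $I$ within the stated time form a set with nonempty interior, but we give no lower bound on its measure. Corollary~\ref{cor:main} thus shows that \eqref{eq:BEA} is sharp as an estimate for all initial data. How fast the energy changes for typical initial data in a chaotic region remains open.

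\end{document}
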